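\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\newcommand{\sched}{\ensuremath{1|\mathrm{prec}|\sum w_jC_j}}
\newcommand{\HC}{\textsc{HalfContainment}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NP}{\mathsf{NP}}

\title{Tight Approximation Bounds for\\ Single-Machine Scheduling with Precedence Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
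In the problem \sched, one orders $N$ jobs on a single machine, subject to precedence constraints, so as to minimize the weighted sum of completion times. The best known approximation ratio is
\[
2-\Omega\big(1/\sqrt{\log N}\big).
\]
We show that the exponent $1/2$ is optimal. For every $\eta>0$, no polynomial-time algorithm achieves ratio $2-(\log N)^{-1/2+\eta}$ unless $\NP$ has randomized subexponential-time algorithms. Earlier work excluded an approximation scheme under this assumption, and constant ratios below $2$ under a strengthening of the Unique Games Conjecture. Starting instead from the recently announced $\NP$-hardness of approximating uniform sparsest cut, we determine the second-order term up to a power of $\log\log N$.

Our reduction amplifies any constant gap for a densest subhypergraph problem. Its main component is a graph on sequences, in which two sequences are adjacent if they agree after each deletes some symbols with the other's permission. We analyze this graph by a greedy density increment.
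\end{abstract}

\section{Introduction}

Sequencing jobs under precedence constraints is one of the oldest problems in scheduling theory, and much of the methodology for rounding scheduling relaxations was developed on it. An instance of \sched\ consists of $N$ jobs with rational processing times $p_j\ge0$ and weights $w_j\ge0$, together with a partial order on the jobs. A schedule runs the jobs one at a time, in an order extending the partial order. Its cost is
\[
\sum_j w_jC_j,
\]
where $C_j$ is the time at which job $j$ finishes. The problem is strongly $\NP$-hard \cite{Law78,LR78}, and several different $2$-approximations were found in the 1990s \cite{HSSW97,CH99,CM99}. Whether the factor $2$ can be improved is one of the ten open problems of Schuurman and Woeginger \cite{SW99}.

On the algorithmic side, Correa and Schulz \cite{CS05} and Amb\"uhl and Mastrolilli \cite{AM09} showed that the problem is a special case of weighted vertex cover. The semidefinite programming algorithm of Karakostas \cite{Kar09} therefore gives ratio $2-\Omega(1/\sqrt{\log N})$. On the hardness side, Amb\"uhl, Mastrolilli and Svensson \cite{AMS11} ruled out an approximation scheme unless $\NP$ has randomized subexponential-time algorithms. Bansal and Khot \cite{BK09} ruled out every constant ratio below $2$, assuming a variant of the Unique Games Conjecture with an extra expansion requirement.

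These results leave open how fast the optimal ratio must approach $2$. The vertex cover instances that come from scheduling are highly structured, so one might expect to do better on them than a general-purpose algorithm does.
\begin{equation}\label{eq:question}
\triangleright\ \textit{How far below $2$ is the best efficiently achievable ratio for \sched?}
\end{equation}

\subsection{Our Results}

Our main result is that the answer to \eqref{eq:question} is $(\log N)^{-1/2+o(1)}$.

\begin{theorem}\label{thm:main}
Fix $\eta\in(0,1/2)$. If a randomized polynomial-time algorithm approximates \sched\ within
\[
2-\frac{1}{(\log N)^{1/2-\eta}},
\]
then $\NP\subseteq\bigcap_{\gamma>0}\mathsf{BPTIME}(2^{m^\gamma})$, where $m$ denotes the input length.
\end{theorem}

In particular, the factor $2$ in the question of \cite{SW99} is optimal under the assumption used in \cite{AMS11}. The only outside result needed for Theorem~\ref{thm:main} is Khot's quasi-random PCP \cite{Kho06}.

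The theorem loses a factor $(\log N)^\eta$ only because that PCP has superpolynomial size. A recent preprint of OpenAI on uniform sparsest cut \cite{OAI26a} supplies a starting point of polynomial size, which we quote as Theorem~\ref{thm:cut}. We have not re-verified that preprint, and only the next statement depends on it.

\begin{theorem}\label{thm:sharp}
Given Theorem~\ref{thm:cut}, there is an absolute constant $C_0$ for which the following holds. Suppose a deterministic polynomial-time algorithm approximates \sched\ within a ratio $r(N)$.
\begin{itemize}
\item[(i)] If $r(N)=2-(\log\log N)^{C_0}/\sqrt{\log N}$ for large $N$, then $\NP\subseteq\bigcap_{\gamma>0}\mathsf{DTIME}(2^{m^\gamma})$.
\item[(ii)] If $r(N)=2-(\log N)^{-1/2+\eta}$ with $\eta\in(0,1/2)$, then $\NP\subseteq\mathsf{DTIME}(2^{\mathrm{polylog}\,m})$.
\item[(iii)] If $r(N)$ is a constant less than $2$, then $\mathsf{P}=\NP$.
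\end{itemize}
\end{theorem}

Both theorems follow from one gap amplification result, Theorem~\ref{thm:gap}. It produces bipartite graphs that either fall apart into $1/\eps$ pieces once an $\eps$ fraction of the vertices is removed, or have an edge between any two sets of density $\eps$. The logarithm of the graph's size grows only as $\eps^{-2}\,\mathrm{polylog}(1/\eps)$.

\begin{remark}
The reduction of \cite{CS05,AM09} has polynomial size, so both theorems carry over to weighted vertex cover. Thus the scheduling instances are as hard as general vertex cover even in the exponent of the second-order term. We do not determine the right power of $\log\log N$.
\end{remark}

\subsection{Related Works}

\paragraph{Scheduling with Precedence Constraints.}
Woeginger \cite{Woe03} showed that the approximation threshold of \sched\ is already attained on bipartite orders in which one side carries all the processing time and the other all the weight. The lower bounds of \cite{AMS11,BK09} use such instances. Our last step, from a bipartite graph to a set of jobs, is the one used by Bansal and Khot \cite{BK09}. Svensson \cite{Sve11} related hard instances of this kind to makespan minimization on identical machines.

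\paragraph{Hardness of Expansion Problems.}
Khot \cite{Kho06} constructed the quasi-random PCP to rule out approximation schemes for bisection, densest subgraph and bipartite clique. Near-perfect constant gaps for bipartite clique were derived from the Small-Set Expansion Hypothesis \cite{RS10} by Manurangsi \cite{Man17}. Recent preprints announce proofs of the Unique Games Conjecture \cite{OAI26b}, of factor $2-\eps$ hardness for vertex cover \cite{OAI26c}, and of constant-factor hardness for uniform sparsest cut \cite{OAI26a}. The last has been applied to treewidth \cite{Bon26} and densest subgraph \cite{DkS26}. These statements concern constant gaps, and the unique games theorem does not assert the expansion required in \cite{BK09}.

\paragraph{Techniques.}
Representing a small set by a long tuple, which is decoded at a coordinate lying in the set, is an idea from the reductions of Raghavendra, Steurer and Tulsiani \cite{RS10,RST12}. Our soundness proofs fix coordinates one at a time, in the spirit of the concentration arguments of Marton \cite{Mar86} and Talagrand \cite{Tal95}. Claim~\ref{cl:shadow} is a shadow inequality, proved by slicing as in the Loomis--Whitney inequality.

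\section{Overview}\label{sec:overview}

\subsection{From Scheduling to Bipartite Graphs}

Given a bipartite graph, spread one unit of processing time over the left vertices and one unit of weight over the right vertices. Require every right vertex to come after its neighbors. If the graph falls into many small pieces, we can process them one by one and collect weight at a steady rate, at cost about $1/2$. If any two sets of density $\eps$ span an edge, almost no weight is collected until almost all the work is done, and the cost is about $1$. We call a graph of the second kind a \emph{disperser}.

To match the algorithm, we must make the two cases hard to distinguish on graphs of size roughly $\exp(\eps^{-2})$.

\subsection{Our Approach: Sequences with Permitted Deletions}

Suppose we already have a gap for small sets. In the YES case, a left set $A$ of density $\delta$ has a neighborhood of density at most $\zeta$. In the NO case, the graph is a disperser even for sets much smaller than $A$.

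A new vertex is a sequence of about $1/\delta$ colored left vertices, together with a short list of right vertices. The list \emph{permits} another sequence to delete any neighbor of a listed vertex. Two new vertices are adjacent if permitted deletions make their sequences agree on a long prefix.

In the YES case, we label a sequence by the color of its first element of $A$. A list of length $b$ permits the deletion of an element of $A$ with probability at most $b\zeta$. Apart from such vertices, adjacent sequences receive the same label.

In the NO case, we take two dense sets and build an adjacent pair symbol by symbol, tracking the product of the two conditional densities. Roughly, at each step either a common symbol loses only a factor $1-O(\tau^2)$, or a symbol given to one side alone gains a factor $1+\Omega(\tau)$. The disperser lets the other side permit that symbol almost for free. For $\tau\approx\sqrt\delta$ the total loss is bounded. Densities cannot exceed $1$, so only about $1/\sqrt\delta$ permissions are ever needed.

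If $\zeta=O(\delta)$, the error is therefore about $\sqrt\delta$, while the sequences have length about $1/\delta$. This is the quadratic relation we want.

\subsection{The Final Reduction}

It remains to obtain a gap with $\zeta=O(\delta)$. Taking products of a constant gap yields only $\zeta=\delta^{c}$ for a small $c>0$, and then $1/\sqrt\delta$ permissions are far too many. We therefore add a second, cheaper kind of permission, which names a single symbol. It handles the frequent steps with small gain and saves the disperser for the rare steps with large gain. The error becomes about $\sqrt\zeta$, regardless of $\delta$.

We can then use the sequence construction twice. The first use is inefficient, but it only has to reach error $1/\mathrm{polylog}(1/\eps)$. A product of majorities turns the result into a gap with $\zeta=O(\delta)$, to which we apply the construction again.

\section{Preliminaries}

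Logarithms are to base $2$. All probability spaces are finite, with positive rational atoms, and Cartesian products carry the product measure. The set $[q]=\{1,\dots,q\}$ carries the uniform measure. We write $x_+=\max(x,0)$.

\subsection{Bipartite Graphs}

A bipartite graph $H=(V,U,E)$ comes with a probability measure on each side, both denoted $\mu$. We put $|H|=|V|+|U|$, and write $\Gamma(A)\subseteq U$ for the neighborhood of $A\subseteq V$.

\begin{definition}
Let $H=(V,U,E)$ be a bipartite graph.
\begin{itemize}
\item $H$ is a \emph{$\rho$-disperser} if any $I\subseteq V$ and $J\subseteq U$ with $\mu(I),\mu(J)\ge\rho$ are joined by an edge. Equivalently, $\mu(I)\ge\rho$ implies $\mu(\Gamma(I))>1-\rho$.
\item $H$ has a \emph{$(\delta,\zeta)$-bottleneck} if some $A\subseteq V$ satisfies $\mu(A)\ge\delta$ and $\mu(\Gamma(A))\le\zeta$.
\item $H$ is \emph{$(q,\eps)$-split} if its vertices can be labeled by $[q]\cup\{\bot\}$ so that no edge joins two distinct labels of $[q]$ and, on each side, $\bot$ has measure at most $\eps$ and every other label has measure at most $1/q$.
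\end{itemize}
\end{definition}

\subsection{The Starting Problem}

\begin{definition}
Fix an integer $d\ge1$ and rationals $0<\nu<y<1$. An instance of $\HC(d,y,\nu)$ is a probability space $(X,\pi)$ with an explicitly listed distribution $\cQ$ on nonempty subsets of $X$. The task is to distinguish the following cases.
\begin{itemize}
\item \textbf{YES}: Some $S\subseteq X$ with $\pi(S)\le1/2$ satisfies $\Pr_{Q\sim\cQ}[Q\subseteq S]\ge y$.
\item \textbf{NO}: Every $g:X\to[0,1]$ with $\E_\pi g\le1/2$ satisfies $\E_{Q\sim\cQ}\min_{x\in Q}g(x)^d\le\nu$.
\end{itemize}
\end{definition}

We use the quasi-random PCP in the following form. Here $X$ is the set of proof positions and $\cQ$ is the query distribution. The completeness in \cite{Kho06} is $(1-O(1/d))2^{-(d-1)}$, and $d$ may be taken large.

\begin{theorem}[\cite{Kho06}]\label{thm:khot}
For every $\gamma>0$ there are an integer $d\ge2$ and a bounded-error randomized reduction with the following properties. It maps a 3-CNF formula of size $m$, in time $2^{O(m^\gamma)}$, to a set $X$ and a distribution $\cQ$ on nonempty subsets of $X$ of size at most $d$.
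\begin{itemize}
\item If the formula is satisfiable, some $S$ with $|S|=|X|/2$ has $\Pr[Q\subseteq S]\ge\frac32\cdot2^{-d}$.
\item Otherwise, every $S$ with $|S|=|X|/2$ has $\Pr[Q\subseteq S]\le2^{-d}+2^{-20d}$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:khot}
With $\pi$ uniform, Theorem~\ref{thm:khot} reduces 3SAT to $\HC(d,\frac32\cdot2^{-d},\frac54\cdot2^{-d})$.
\end{corollary}

\begin{proof}
Only the NO case needs an argument. We may assume that $|X|$ is large in terms of $d$, since otherwise exhaustive search separates the two cases. Given $g$, put each $x$ into $S$ independently with probability $(1-\frac1{10d})g(x)$. By Chebyshev's inequality, $|S|>|X|/2$ with probability at most $100d^2/|X|$. A set of size at most $|X|/2$ is contained in one of size exactly $|X|/2$. Since $(1-\frac1{10d})^d\ge0.9$,
\[
0.9\,\E_Q\min_{x\in Q}g(x)^d\le\Pr_{S,Q}[Q\subseteq S]\le2^{-d}+2^{-20d}+\frac{100d^2}{|X|}\le0.9\cdot\tfrac54\cdot2^{-d}.\qedhere
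\]
\end{proof}

\subsection{Reduction from Bipartite Graphs to Scheduling}

Given $H=(V,U,E)$, create one job per vertex. A job $v\in V$ has processing time $\mu(v)$ and weight $0$. A job $u\in U$ has processing time $0$ and weight $\mu(u)$. Job $v$ must precede job $u$ whenever $vu\in E$.

\begin{lemma}[cf.\ \cite{BK09}]\label{lem:sched}
Let $1/\eps$ be an integer. If $H$ is $(1/\eps,\eps)$-split, some schedule costs at most $(1+5\eps)/2$. If $H$ is an $\eps$-disperser, every schedule costs at least $1-2\eps$. In particular, a $(2-14\eps)$-approximation distinguishes the two cases.
\end{lemma}

\begin{proof}
In the first case, run the jobs of $V$ labeled $\bot$. Then, for $i=1,\dots,1/\eps$, run the jobs of $V$ labeled $i$ followed by the jobs of $U$ labeled $i$. Finish with the jobs of $U$ labeled $\bot$. This order is feasible, and its cost is at most
\[
\eps+\sum_{i=1}^{1/\eps}\eps(\eps+i\eps)=\frac{1+5\eps}{2}.
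\]
In the second case, fix a schedule. The jobs of $V$ that finish after time $1-\eps$ have measure at least $\eps$. Their neighbors have measure more than $1-\eps$ and also finish after time $1-\eps$. The cost is thus at least $(1-\eps)^2\ge1-2\eps$. Finally, $(2-14\eps)(1+5\eps)/2<1-2\eps$.
\end{proof}

\section{The Gap Amplification Theorem}

\begin{theorem}\label{thm:gap}
For all $d,y,\nu$ there is a constant $C$ such that the following holds. Let $1/\eps\ge4$ be an integer. An instance of $\HC(d,y,\nu)$ of bit length $n\ge2$ can be transformed, deterministically and in time
\[
n^{\eps^{-2}\log^C(1/\eps)},
\]
into a bipartite graph that is $(1/\eps,\eps)$-split in the YES case and an $\eps$-disperser in the NO case.
\end{theorem}

We state the three ingredients now and prove them in Sections~\ref{sec:shadow}--\ref{sec:majority}. Each construction is deterministic and runs in time polynomial in the lengths of its input and output. All parameters are rational.

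\begin{lemma}[Shadows]\label{lem:shadow}
For all $d,y,\nu$ there is a constant $c$ such that the following holds. For every $\zeta\in(0,1/2]$ one can compute $\delta\in[\zeta^c,\zeta]$ and transform any instance of $\HC(d,y,\nu)$ of bit length $n$ into a graph $H$ with $\log|H|\le\zeta^{-c}\log n$. In the YES case, $H$ has a $(\delta,\zeta)$-bottleneck. In the NO case, $H$ is a $\zeta\delta$-disperser.
\end{lemma}

For $\eps\in(0,1/2]$, define
\[
L(\eps)=\lceil\log(2/\eps^2)\rceil,\qquad \zeta(\eps)=\frac{\eps^2}{2^{14}L(\eps)^3}.
\]

\begin{lemma}[Sequences]\label{lem:sequence}
Let $\eps\in(0,1/2]$, $q\ge2$, $\zeta=\zeta(\eps)$ and $0<\delta\le\zeta$. Any graph $H$ can be transformed into a graph $H'$ with
\[
\log|H'|=O\Big(\frac{L(\eps)}{\delta}\log\frac{q|H|}{\delta}\Big)
\]
such that:
\begin{itemize}
\item[(a)] If $H$ has a $(\delta,\zeta)$-bottleneck, then $H'$ is $(q,\eps)$-split.
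\item[(b)] If $H$ is a $\zeta\delta$-disperser, then $H'$ is an $\eps$-disperser.
\end{itemize}
\end{lemma}

\begin{lemma}[Majorities]\label{lem:majority}
For every $\zeta\in(0,1/2]$ one can compute $\delta\in[\zeta/16,\zeta]$ and $\eps_1\in(0,1/2]$, with $1/\eps_1=O(\log^5(1/\zeta))$, for which the following holds. Any graph $H$ can be transformed into a graph $H'$ with $\log|H'|\le\eps_1^{-1}\log|H|$ such that:
\begin{itemize}
\item[(a)] If $H$ is $(2,\eps_1)$-split, then $H'$ has a $(\delta,\zeta)$-bottleneck.
\item[(b)] If $H$ is an $\eps_1$-disperser, then $H'$ is a $\zeta\delta$-disperser.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Put $\Lambda=\log(1/\eps)\ge2$ and $\zeta=\zeta(\eps)$. Let $\delta,\eps_1$ be given by Lemma~\ref{lem:majority} for this $\zeta$, and put $\zeta_1=\zeta(\eps_1)$. Then $1/\eps_1$ and $1/\zeta_1$ are at most $\Lambda^{O(1)}$, and $1/\delta=O(\Lambda^3/\eps^2)$.

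Lemma~\ref{lem:shadow} with parameter $\zeta_1$ gives a graph $H_1$ and a number $\delta_1\ge\Lambda^{-O(1)}$. We then apply Lemmas~\ref{lem:sequence}, \ref{lem:majority} and \ref{lem:sequence} in turn:
\begin{center}
\begin{tabular}{llll}
Graph & Obtained by & YES case & NO case\\ \hline
$H_1$ & Lemma~\ref{lem:shadow} & $(\delta_1,\zeta_1)$-bottleneck & $\zeta_1\delta_1$-disperser\\
$H_2$ & Lemma~\ref{lem:sequence} & $(2,\eps_1)$-split & $\eps_1$-disperser\\
$H_3$ & Lemma~\ref{lem:majority} & $(\delta,\zeta)$-bottleneck & $\zeta\delta$-disperser\\
$H_4$ & Lemma~\ref{lem:sequence} & $(1/\eps,\eps)$-split & $\eps$-disperser
\end{tabular}
\end{center}
For $i\le3$ we have $\log|H_i|\le\Lambda^{O(1)}\log n$. Hence $\log|H_4|\le\eps^{-2}\Lambda^{O(1)}\log n$. Each vertex measure is a product of at most $\eps^{-2}\Lambda^{O(1)}$ factors, each an input probability or the reciprocal of an integer with $O(\Lambda)$ bits. The time bound follows.
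\end{proof}

\section{From a Constant Gap to a Small-Set Gap}\label{sec:shadow}

This section proves Lemma~\ref{lem:shadow}. Fix a rational $\kappa>1$ with $\nu\kappa^{2d+1}\le y$ and $y\kappa\le1$. Let $R$ be the least positive integer such that
\begin{equation}\label{eq:R}
(R+1)\kappa^{-R}\le\zeta\qquad\text{and}\qquad\exp\Big(-\frac{\kappa^R}{2R+2}\Big)<(y/\kappa)^R.
\end{equation}
Then $R=O(\log(1/\zeta))$. Put $\delta=y^R$, so that $\zeta^{O(1)}\le\delta\le\kappa^{-R}\le\zeta$ and
\begin{equation}\label{eq:zd}
\zeta\delta\ge(y/\kappa)^R\ge\nu^R\kappa^{2dR}.
\end{equation}

\subsection{A Shadow Inequality}

We identify $\cQ$ with the probability space on its support. A word $(x_1,\dots,x_\ell)\in X^\ell$ \emph{occurs} in $(Q_1,\dots,Q_r)\in\cQ^r$ if there are indices $j_1<\dots<j_\ell$ with $x_i\in Q_{j_i}$ for all $i$. The \emph{weight} of the word is $\prod_i2\pi(x_i)$. The empty word has weight $1$ and occurs in every tuple. For $D\subseteq\cQ^r$, let $W(D)$ be the total weight of the words, of all lengths, that occur in some member of $D$.

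\begin{claim}\label{cl:shadow}
In the NO case, every $D\subseteq\cQ^r$ satisfies $\mu(D)\le\nu^rW(D)^d$.
\end{claim}

\begin{proof}
We use induction on $r$. The cases $r=0$ and $D=\emptyset$ are immediate. Otherwise, let $D_Q\subseteq\cQ^{r-1}$ be the slice of $D$ with first coordinate $Q$, and define
\[
g(x)=\max_{Q\ni x}\frac{W(D_Q)}{W(D)},
\]
where an empty maximum is $0$. A word occurring in a member of $D_Q$ also occurs in a member of $D$, so $g\le1$. If $x\in Q$, the same holds after prefixing the word with $x$. Thus the words counted by $W(D)$ that begin with $x$ have total weight at least $2\pi(x)g(x)W(D)$. Summing over $x$ gives $\E_\pi g\le1/2$. Therefore
\[
\mu(D)=\E_Q\mu(D_Q)\le\nu^{r-1}\E_QW(D_Q)^d\le\nu^{r-1}W(D)^d\,\E_Q\min_{x\in Q}g(x)^d\le\nu^rW(D)^d.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:shadow}}

\textbf{Construction.} Let $V=\cQ^R$. For $1\le\ell\le R$, put $n_\ell=\lfloor2^\ell\kappa^{-R}\rfloor$, and let $U=\prod_{\ell=1}^R(X^\ell)^{n_\ell}$. A right vertex is thus a list containing $n_\ell$ words of each length $\ell$. Join $v$ to $u$ if some word of $u$ occurs in $v$. A right vertex has at most $R2^{R+1}$ letters, so $\log|H|\le\zeta^{-O(1)}\log n$.

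\textbf{Completeness.} Let $S$ witness the YES case, and let $A$ consist of the tuples all of whose coordinates are subsets of $S$. Then $\mu(A)\ge y^R=\delta$. A word occurring in a member of $A$ has all its letters in $S$. By a union bound and \eqref{eq:R},
\[
\mu(\Gamma(A))\le\sum_\ell n_\ell2^{-\ell}\le R\kappa^{-R}\le\zeta.
\]

\textbf{Soundness.} Let $D\subseteq V$ have $\mu(D)\ge\zeta\delta$. Claim~\ref{cl:shadow} and \eqref{eq:zd} give $W(D)\ge\kappa^{2R}$. So for some $\ell\in\{0,\dots,R\}$, a random word from $X^\ell$ occurs in a member of $D$ with probability at least $2^{-\ell}\kappa^{2R}/(R+1)$. This probability is at most $1$, so
\[
2^\ell\ge\frac{\kappa^{2R}}{R+1}\ge\kappa^R.
\]
It follows that $\ell\ge1$ and $n_\ell\ge2^{\ell-1}\kappa^{-R}$. The words of a random right vertex are independent, and hence
\[
1-\mu(\Gamma(D))\le\exp\Big(-n_\ell\cdot\frac{2^{-\ell}\kappa^{2R}}{R+1}\Big)\le\exp\Big(-\frac{\kappa^R}{2R+2}\Big)<\zeta\delta
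\]
by \eqref{eq:R} and \eqref{eq:zd}. \qed

\section{Sequences with Permitted Deletions}\label{sec:sequence}

This section proves Lemma~\ref{lem:sequence}, the main step of the reduction. Write $L=L(\eps)$, so that $2/\eps^2\le e^L$, and set
\[
t=\Big\lceil\frac L\delta\Big\rceil,\qquad\tau=\frac{\eps}{512L^2},\qquad\lambda=\frac1{8\tau t},\qquad a=\Big\lfloor\frac{4L}\lambda\Big\rfloor+1,\qquad b=\Big\lfloor\frac{4L}\tau\Big\rfloor+1.
\]
The assumption $\delta\le\zeta=\eps^2/(2^{14}L^3)$ gives
\begin{equation}\label{eq:params}
t\delta\le2L,\qquad\lambda\le\frac12,\qquad a\le\frac{\eps t}{16L}+1\le t,\qquad b\le\frac{2560L^3}{\eps}\le t.
\end{equation}

\subsection{The Construction}

Let $H=(V,U,E)$. First replace each left vertex by $\lceil1/\delta\rceil$ twins that share its measure equally. This preserves both the bottleneck and the disperser properties, and every left vertex now has measure at most $\delta$.

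A \emph{symbol} is an element $\sigma=(v,i)$ of $\Sigma=V\times[q]$, and $i$ is its \emph{color}. We call $\sigma$ adjacent to $u\in U$ if $vu\in E$. Both sides of $H'$ are copies of
\[
Z=\Sigma^{t+a+b}\times\Sigma^a\times U^b.
\]
The three parts of $z\in Z$ are its \emph{text}, its \emph{weak list} and its \emph{strong list}. We say that $z$ \emph{permits} $\sigma$ if $\sigma$ appears in the weak list of $z$, or is adjacent to an entry of the strong list of $z$.

A left vertex $z$ is adjacent to a right vertex $z'$ if one can
\begin{itemize}
\item delete from the text of $z$ some entries that $z'$ permits, and
\item delete from the text of $z'$ some entries that $z$ permits,
\end{itemize}
so that the remaining texts begin with the same $t$ symbols.

By \eqref{eq:params}, a vertex has at most $5t\le10L/\delta$ coordinates, which gives the size bound. Adjacency can be tested in time polynomial in $|Z|$ by trying all sets of deletions.

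\subsection{Completeness}

Suppose $\mu(A)\ge\delta$ and $\mu(\Gamma(A))\le\zeta$. Since atoms have measure at most $\delta$, we may pass to a subset and assume $\mu(A)\le2\delta$. Call the symbols in $A\times[q]$ \emph{special}.

On both sides, label $z$ by $\bot$ if it permits a special symbol, or if none of the first $t$ symbols of its text is special. Otherwise label $z$ by the color of the first special symbol in its text. Whether $z$ receives $\bot$ does not depend on any color, so each label in $[q]$ has measure at most $1/q$. By \eqref{eq:params}, the measure of $\bot$ is at most
\[
2\delta a+\zeta b+(1-\delta)^t\le\Big(\frac\eps4+2\delta\Big)+\frac{2560}{2^{14}}\,\eps+\frac{\eps^2}2\le\eps.
\]
Now let $z,z'$ be adjacent, with neither labeled $\bot$. No deleted entry is special. So the first special symbol of each text survives, and it stays within the first $t$ positions. It is therefore the first special symbol of the common prefix, and the two labels agree. This proves part (a).

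\subsection{Soundness}

Suppose $H$ is a $\rho$-disperser, where $\rho=\zeta\delta$. Let $I,J\subseteq Z$ have measure at least $\eps$. We build adjacent vertices $z\in I$ and $z'\in J$ by filling each of their three parts from left to right.

At any moment, let $\alpha$ be the probability that a random completion of $z$ lies in $I$. Define $\beta$ likewise for $z'$ and $J$. Our potential is $\Phi=\alpha\beta$. Initially $\Phi\ge\eps^2$, and always $\Phi\le1$. We allow three kinds of moves. In the first two, the roles of $z$ and $z'$ may be exchanged.
\begin{itemize}
\item A \emph{strong move} appends a symbol $\sigma$ to the text of $z$, and a vertex adjacent to $\sigma$ to the strong list of $z'$.
\item A \emph{weak move} appends a symbol $\sigma$ to the weak list of $z'$, and optionally appends $\sigma$ to the text of $z$.
\item A \emph{common move} appends the same symbol to both texts.
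\end{itemize}

\begin{claim}\label{cl:move}
Suppose that $\Phi\ge\eps^2/2$ and none of the six parts is full. Then there is a strong move multiplying $\Phi$ by at least $1+\tau/2$, a weak move multiplying it by at least $1+\lambda/2$, or a common move multiplying it by at least $1-1/(2t)$.
\end{claim}

\begin{proof}
Let $p(\sigma)$ be the factor by which $\alpha$ changes when $\sigma$ is appended to the text of $z$. Let $p'(\sigma)$, $r'(\sigma)$ and $s'(u)$ be the factors by which $\beta$ changes when we append to the text, the weak list and the strong list of $z'$, respectively. Each of these functions is nonnegative and has mean $1$. Each is at most $2/\eps^2$, because $\alpha,\beta\ge\Phi\ge\eps^2/2$. Hence the integral of any of them over a set of measure less than $\rho$ is at most
\begin{equation}\label{eq:xi}
\xi:=\frac{2\rho}{\eps^2}=\frac{\delta}{2^{13}L^3}\le\frac1{16t}=\frac{\tau\lambda}2\le\frac\tau4.
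\end{equation}

\textbf{Case 1.} Suppose that $D=\{\sigma:p(\sigma)>1+\tau\}$ has measure at least $\rho$. Its projection to $V$ also has measure at least $\rho$. So the set $Y$ of right vertices adjacent to a symbol of $D$ has measure more than $1-\rho$. By \eqref{eq:xi}, $\E[s'\mathbf 1_Y]\ge1-\xi$, and some $u\in Y$ has $s'(u)\ge1-\xi$. Choose $\sigma\in D$ adjacent to $u$. The resulting strong move multiplies $\Phi$ by
\[
p(\sigma)s'(u)\ge(1+\tau)(1-\tau/4)\ge1+\tau/2.
\]

\textbf{Case 2.} Suppose that $f=\min((p-1)_+,\tau)$ has $\E f\ge\lambda$. In a weak move with symbol $\sigma$, we append $\sigma$ to the text of $z$ exactly when $p(\sigma)>1$. The best such move multiplies $\Phi$ by
\[
M=\max_\sigma\ r'(\sigma)\max(p(\sigma),1).
\]
Since $\max(p,1)\ge1+f$ and $0\le f\le1$,
\[
1=\E r'\le M\,\E\frac1{1+f}\le M\,\E\Big(1-\frac f2\Big)\le M\Big(1-\frac\lambda2\Big).
\]
Thus $M\ge1+\lambda/2$.

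\textbf{Case 3.} Suppose that neither case applies, for $p$ or, with the roles exchanged, for $p'$. Then
\[
\E(1-p')_+=\E(p'-1)_+\le\lambda+\xi.
\]
Splitting according to whether $p\le1+\tau$, we obtain
\[
\E\big[(p-1)_+(1-p')_+\big]\le\tau\,\E(1-p')_++\xi\le\tau\lambda+2\xi\le2\tau\lambda.
\]
The same bound holds with $p$ and $p'$ exchanged. Hence
\[
\E[pp']=1+\E[(p-1)(p'-1)]\ge1-4\tau\lambda=1-\frac1{2t}.
\]
Some $\sigma$ therefore has $p(\sigma)p'(\sigma)\ge1-1/(2t)$, and this is the required common move.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sequence}(b)]
Apply Claim~\ref{cl:move} repeatedly until $t$ common moves have been made. We check that its hypotheses continue to hold. After $k_s$ strong moves, $k_w$ weak moves and $k_c\le t$ common moves,
\[
1\ge\Phi\ge\eps^2\Big(1-\frac1{2t}\Big)^{k_c}\Big(1+\frac\tau2\Big)^{k_s}\Big(1+\frac\lambda2\Big)^{k_w}\ge\frac{\eps^2}2\exp\Big(\frac{\tau k_s+\lambda k_w}4\Big).
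\]
So $\Phi\ge\eps^2/2$, and
\[
k_s\le4L/\tau<b,\qquad k_w\le4L/\lambda<a.
\]
No list is full, and each text has at most $k_c+k_s+k_w<t+a+b$ entries. The process can therefore always continue. Since $k_s$ and $k_w$ are bounded, it reaches $t$ common moves.

At that point $\alpha,\beta>0$, so the partial vertices extend to some $z\in I$ and $z'\in J$. Every text entry placed by a strong or weak move is permitted by the other vertex. After these entries are deleted, both texts begin with the $t$ symbols of the common moves. Thus $z$ and $z'$ are adjacent.
\end{proof}

\section{A Small-Set Gap with Constant Loss}\label{sec:majority}

This section proves Lemma~\ref{lem:majority}. Set
\[
R=\lceil\log(1/\zeta)\rceil+2,\quad\delta=2^{-R-1},\quad w=4R+1,\quad K=\big(4R(w+1)\big)^2,\quad\eps_1=\frac1{8KR}.
\]
Then $\zeta/16\le\delta\le\zeta$, $\zeta\delta\ge2^{-2R}$ and $1/\eps_1=O(R^5)$.

\textbf{Construction.} Given $H=(V,U,E)$, let $H'$ have sides $V^{KR}$ and $U^{KR}$. Join $(v_j)_j$ to $(u_j)_j$ if $v_ju_j\in E$ for all but at most $w$ indices $j$. We have $\log|H'|\le KR\log|H|$.

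\textbf{Completeness.} Suppose $H$ is $(2,\eps_1)$-split, and let $A_0$ be the set of left vertices labeled $1$. Then $\mu(A_0)\ge1/2-\eps_1$ and $\mu(\Gamma(A_0))\le1/2+\eps_1$. Divide the coordinates into $R$ blocks of size $K$. Let $A$ consist of the left tuples having at least $K/2$ entries from $A_0$ in every block. A neighbor of $A$ has at least $K/2-w$ entries from $\Gamma(A_0)$ in every block.

Changing the bias of $K$ independent coins by at most $\eps_1$ changes the probability of any event by at most $K\eps_1\le1/(4R)$. The number $K$ is even, and every atom of the distribution $\mathrm{Bin}(K,1/2)$ has probability at most $1/\sqrt K$. Therefore
\begin{align*}
\mu(A)&\ge\Big(\frac12-\frac1{4R}\Big)^R\ge2^{-R-1}=\delta,\\
\mu(\Gamma(A))&\le\Big(\frac12+\frac{w+1}{\sqrt K}+\frac1{4R}\Big)^R=2^{-R}\Big(1+\frac1R\Big)^R\le\zeta.
\end{align*}

\textbf{Soundness.} Suppose $H$ is an $\eps_1$-disperser. Let $I\subseteq V^{KR}$ and $J\subseteq U^{KR}$ have measure at least $\zeta\delta$. We choose the pairs $(v_j,u_j)$ in order, again tracking the product $\Phi$ of the conditional measures of $I$ and $J$. Initially $\Phi\ge2^{-4R}$. At each step, let $p(v)$ and $p'(u)$ be the factors by which the two conditional measures would change. Both have mean $1$.

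If one of these functions takes a value at least $2$, choose such a point, together with a point where the other function is at least $1$. This at least doubles $\Phi$. Call such a step \emph{exceptional}.

Otherwise $p,p'<2$ everywhere. The set $\{p\ge1-2\eps_1\}$ then has measure at least $\eps_1$, as otherwise $\E p<2\eps_1+(1-2\eps_1)=1$. The same holds for $p'$. The disperser provides an edge between these two sets, and choosing it multiplies $\Phi$ by at least $(1-2\eps_1)^2$.

Together, the steps that are not exceptional multiply $\Phi$ by at least $1-4KR\eps_1=1/2$. Since $\Phi\le1$, at most $4R+1=w$ steps are exceptional. At the end $\Phi>0$, so the two tuples belong to $I$ and $J$, and they are adjacent. \qed

\section{Proof of Theorem~\ref{thm:main}}

Suppose the algorithm exists, and fix $\gamma>0$. Given a formula of size $m$, Corollary~\ref{cor:khot} produces an instance of \HC\ of bit length $n$, where $\log n=O(m^\gamma)$. Apply Theorem~\ref{thm:gap} with $1/\eps=\lceil m^{\gamma/\eta}\rceil$, and form the scheduling instance of Lemma~\ref{lem:sched}. Since $\log n=O(\eps^{-\eta})$, the number $N$ of jobs satisfies
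\begin{equation}\label{eq:size}
\log N=O\big(\eps^{-2-\eta}\log^C(1/\eps)\big),
\end{equation}
with constants depending only on $\gamma$. We have $(2+\eta)(1/2-\eta)<1$. So for large $m$,
\[
(\log N)^{-1/2+\eta}\ge14\eps.
\]
By Lemma~\ref{lem:sched}, the cost of the schedule returned by the algorithm decides satisfiability with bounded error. The total running time is $2^{m^{O(\gamma/\eta)}}$, where the implied constant is absolute. Since $\gamma$ was arbitrary, the theorem follows. \qed

\section{Proof of Theorem~\ref{thm:sharp}}

We use the sparsest cut reduction of \cite[Theorem 1.1 and Section 8]{OAI26a}. Besides the gap, we need that its total edge weight is bounded and that the cut in the satisfiable case is balanced. These properties are recorded in \cite[Lemma 3]{Bon26}.

\begin{theorem}[\cite{OAI26a,Bon26}]\label{thm:cut}
There is an absolute constant $\theta>0$ such that, for every integer $h\ge1$, there are an integer $B\ge1$ and a polynomial-time reduction with the following properties. It maps a 3-CNF formula to a graph with nonnegative rational edge weights of total at most $B$.
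\begin{itemize}
\item If the formula is satisfiable, some cut of weight at most $1$ has at least a $\theta$ fraction of the vertices on each side.
\item Otherwise, every set containing an $s$ fraction of the vertices has cut weight at least $hs(1-s)$.
\end{itemize}
\end{theorem}

A related passage from this gap to densest subgraph appears in \cite{DkS26}. We prove the version we need.

\begin{lemma}\label{lem:np}
Given Theorem~\ref{thm:cut}, $\HC(2,y,\nu)$ is $\NP$-hard for some absolute constants $0<\nu<y<1$.
\end{lemma}

\begin{proof}
Put $k=\lceil6/\theta\rceil$, apply Theorem~\ref{thm:cut} with $h=2k$, and put $M=kB$. Let $P$ be the vertex set and $c_{uv}$ the edge weights. Add a loop to make the total weight exactly $B$. Let $\deg(v)$ be the weighted degree, with loops counted twice.

\textbf{Construction.} Let $X=P\times\{0,1\}$, with
\[
\pi(v,i)=\frac{\deg(v)/2+M/|P|}{2(B+M)}.
\]
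Give weights to the following three families of subsets of $X$:
\begin{itemize}
\item $\{(u,i),(v,i)\}$ has weight $c_{uv}$, for each edge $uv$ and $i\in\{0,1\}$;
\item $\{(v,i)\}$ has weight $M/|P|$, for each $(v,i)\in X$;
\item $\{(u,0),(v,1)\}$ has weight $k/|P|^2$, for each $(u,v)\in P^2$.
\end{itemize}
The total weight is $F=2B+2M+k$. Dividing by $F$ defines $\cQ$. Set $y=(B+M+2)/F$ and $\nu=(B+M+1)/F$.

\textbf{Completeness.} Let $(T,P\setminus T)$ be the promised cut, and take $S=(T\times\{0\})\cup((P\setminus T)\times\{1\})$. Then $\pi(S)=1/2$. The sets inside $S$ from the three families have weight at least $B-1$, $M$ and $k\theta/2\ge3$, respectively. So $\Pr[Q\subseteq S]\ge y$.

\textbf{Soundness.} Let $g:X\to[0,1]$ have $\E_\pi g\le1/2$. Write $g_i=g(\cdot,i)$ and $s_i=\E g_i$, where means and variances over $P$ are uniform. Put $\Delta=\sum_{v,i}\deg(v)g_i(v)/2$. The constraint on $g$ reads
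\begin{equation}\label{eq:budget}
\Delta+M(s_0+s_1)\le B+M.
\end{equation}
In particular, $s_1\le1-s_0+1/k$. Integrating the cut bound over the level sets of $g_0$ gives
\[
\sum_{uv}c_{uv}|g_0(u)-g_0(v)|\ge\frac h2\E_{u,v\in P}|g_0(u)-g_0(v)|\ge2k\Var(g_0).
\]
Let $e_0=\E[g_0(1-g_0)]$, so that $s_0(1-s_0)=\Var(g_0)+e_0$. We bound the contribution of each family to $F\cdot\E_Q\min_{x\in Q}g(x)^2$.
\begin{itemize}
\item Since $\min(x,x')^2\le(x+x'-|x-x'|)/2$ on $[0,1]^2$, the first contributes at most $\Delta-k\Var(g_0)$.
\item The second contributes $M(\E g_0^2+\E g_1^2)\le M(s_0+s_1)-Me_0$.
\item The third contributes at most $ks_0s_1\le k\Var(g_0)+ke_0+1$.
\end{itemize}
By \eqref{eq:budget} and $M\ge k$, the sum is at most $B+M+1=F\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Combine Lemma~\ref{lem:np}, Theorem~\ref{thm:gap} and Lemma~\ref{lem:sched}. For an absolute constant $C$, a $(2-14\eps)$-approximation then decides formulas of size $m$ through instances with
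\[
\log N\le\eps^{-2}\log^C(1/\eps)\log m.
\]
The logarithm of the total running time is at most a constant times the right-hand side.

For (iii), take $\eps$ to be a small constant. For (ii), take $1/\eps=\lceil(\log m)^{1/\eta}\rceil$. Then \eqref{eq:size} holds, so the ratio is at most $2-14\eps$ for large $m$, and the running time is quasi-polynomial.

For (i), fix $\gamma\in(0,1)$ and take $1/\eps=\lceil m^\gamma\rceil$. If necessary, add jobs of zero length and weight so that $\log N\ge1/\eps$. With $C_0=C+1$ and $m$ large,
\[
\frac{(\log\log N)^{C_0}}{\sqrt{\log N}}\ge\eps\cdot\frac{(\gamma\log m)^{C+1}}{(\log m)^{(C+1)/2}}\ge14\eps.
\]
So 3SAT is decided in time $2^{O(m^{3\gamma})}$, and $\gamma$ is arbitrary.
\end{proof}

\appendix
\section{The Matching Upper Bound}

We recall how the known upper bound follows from the literature, including the treatment of weights.

\begin{fact}[\cite{CS05,AM09,Kar09}]
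The problem \sched\ has a polynomial-time approximation algorithm with ratio $2-\Omega(1/\sqrt{\log N})$.
\end{fact}

\begin{proof}
By \cite{CS05,AM09}, an $r$-approximation for weighted vertex cover on $k=O(N^2)$ vertices gives an $r$-approximation for \sched. Karakostas \cite{Kar09} achieves ratio $2-\Omega(1/\sqrt{\log k})$ on unweighted graphs with $k$ vertices.

To remove the weights, use a $2$-approximation to find $B\in[\mathrm{OPT},2\,\mathrm{OPT}]$. We may assume $B>0$. Cap all weights at $5B$, and round them up to positive multiples of $B/k^2$. The optimum grows by at most $B/k$, and no $2$-approximate cover uses a capped vertex. Replace a vertex of weight $jB/k^2$ by $j$ pairwise nonadjacent twins. The resulting unweighted graph has $O(k^3)$ vertices, and a minimal cover contains all or none of each class of twins. Applying \cite{Kar09} to it gives ratio $(2-\Omega(1/\sqrt{\log k}))(1+2/k)$, as required.
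\end{proof}

\end{document}
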